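\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Neck Pinching Under Mean Curvature Flow to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We expand a nondegenerate neckpinch of the mean curvature flow to all orders in a full space-time neighbourhood of the singular point, so before, at and after the collapse. No symmetry is assumed. The expansion depends on the solution only through one symmetric matrix, and this matrix determines the flow up to an error of power size. In particular, any two nondegenerate singularities modelled on $\R\times S^{d-1}$ agree up to such an error after a rigid motion and a dilation. For $d\ge3$ the exponent is optimal.

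\section{Introduction}
This paper concerns the shape of a hypersurface $M_t\subset\R^{d+1}$, moving by mean curvature, while one of its necks closes and just afterwards. Let $d=k+m$ with $k,m\geq1$. We write points as $X=(x,z)\in\R^k\times\R^{m+1}$, with $z=r\theta$ and $\theta\in S^m$. Ordinary necks have $k=1$. The singularity is placed at $X=0$, $t=0$. For a graph $r=u(x,\theta,t)$ we use the collapse variables
$$y=|t|^{-1/2}x,\qquad \tau=-\log|t|,\qquad v=|t|^{-1/2}u ,$$
in which the shrinking cylinder is $v=\sqrt{2m}$.

Pinching of surfaces of revolution was studied by Huisken \cite{Hu} and by Angenent and Vel\'azquez \cite{AV}, among others. Gang and Sigal \cite{GS} treated an open set of even surfaces of revolution. They showed that the neck closes at one point, with a modulated version of the profile $v^2=2m+my^2/\tau$ and a remainder $O(\langle y\rangle^3\tau^{-2})$. In $\R^3$ the symmetry assumptions were removed by Gang, Knopf and Sigal \cite{GKS} and by Gang and Knopf \cite{GK}.

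Sun and Xue \cite{SX1} found the first term of $v-\sqrt{2m}$ at a general cylindrical singularity. For a symmetric $k\times k$ matrix $S$ put $h_S:=y\cdot Sy-2\tr S$, and let $h:=h_I$. They call the singularity nondegenerate if
\begin{equation}\label{nondeg}
v=\sqrt{2m}\,\Big(1+\frac h{4\tau}\Big)+o(\tau^{-1})
\end{equation}
on bounded sets. Their estimates, recalled in Theorem \ref{known}, hold for $|y|\le K\sqrt\tau$. In the original variables this region shrinks to a point.

Sun, Wang and Xue \cite{SWX} proved that a nondegenerate singularity is isolated in space-time, determined the change of topology, and showed that $M_0$ is a cusp with $u^2=(1+o(1))\,m|x|^2/\log|x|^{-2}$.

Nondegenerate singularities are stable, by Sun and Xue \cite{SX2} and by Choi, Daskalopoulos and Sesum \cite{CDS}. For generic closed surfaces in $\R^3$ they are the only nonspherical singularities, by Sz\'ekelyhidi \cite{Sz} and by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS}. The last paper also contains estimates on the geometry after the singular time.

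In what follows a \emph{neckpinch} is a unit-regular, cyclic mod $2$, integral Brakke flow of bounded entropy, defined for $t$ near $0$, such that $|t|^{-1/2}M_t$ converges locally smoothly to $\R^k\times S^m(\sqrt{2m})$, with multiplicity one, as $t\uparrow0$, and \eqref{nondeg} holds. The solutions of \cite{GS,GKS,GK}, continued past the collapse, are examples. Near the origin a neckpinch has the form $M_t=\{F=-t\}$, where $-F$ is the arrival time (Theorem \ref{known}). Away from the origin,
\begin{equation}\label{E}
\cE(F):=\Delta F-\frac{\nabla^2F(\nabla F,\nabla F)}{|\nabla F|^2}-1=0 .
\end{equation}

To state the result we need some notation. Put $L(a):=\log a^{-2}$ and $\hat x:=x/|x|$. Let $b$ be the profile of the bowl soliton \cite{AW,CSS},
\begin{equation}\label{bowl}
\frac{b''}{1+b'^2}+\frac{m\,b'}{\xi}=1,\qquad b(0)=b'(0)=0,
\end{equation}
and let $c_m:=\lim_{\xi\to\infty}\big(b(\xi)-\xi^2/2m+\log\xi\big)$. For each $N\ge1$ and each symmetric $k\times k$ matrix $Q$ we construct in Section \ref{almost} a function
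\begin{equation}\label{FN}
F_{N,Q}(x,z)=-\frac12\,x\cdot Bx+\sum_{j=0}^NG_j(B;Bx,z).
\end{equation}
Here $G_j$ is a universal homogeneous polynomial of degree $j$ in $B$, whose coefficients are obtained from $b$ by quadratures. The matrix $B=B(s)$ is evaluated at a scale $s$ comparable to $|Bx|+r$. It solves a universal ordinary differential equation, and $Q$ is the constant of integration:
\begin{equation}\label{Basym}
B^{-1}=\big(\lambda+(m-k-4)\log\lambda\big)I+Q+O\Big(\frac{\log\lambda}\lambda\Big),\qquad\lambda:=L(s).
\end{equation}

\begin{theorem}\label{main}
Let $M_t=\{F=-t\}$ be a neckpinch. There is a unique symmetric matrix $Q$ such that the following statements hold near the origin.
\begin{enumerate}
\item[(i)] For every $N\ge1$, with $L=L(|X|)$,
\begin{equation}\label{exp}
|F-F_{N,Q}|\lesssim\Big(r^2+\frac{|x|^2}L\Big)L^{-N-1}.
\end{equation}
\item[(ii)] On the singular surface $M_0$, with $L=L(|x|)$,
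\begin{equation}\label{cusp}
\frac{m|x|^2}{r^2}=L+(m-k-3)\log L+\hat x\cdot Q\hat x+k-\log m+O\Big(\frac{\log L}L\Big).
\end{equation}
For small $t>0$ the surface $M_t$ meets every ray from the origin in $\R^k\times\{0\}$. At each such tip $(x,0)$,
\begin{equation}\label{tip}
\frac{|x|^2}{2t}=\tau+(m-k-3)\log\tau+\hat x\cdot Q\hat x-\log2-2c_m+O\Big(\frac{\log\tau}\tau\Big),
\end{equation}
and, with $\varepsilon=(2t/\tau)^{1/2}$, locally uniformly in $(x',z')$,
\begin{equation}\label{cap}
\varepsilon^{-2}\big(F(x+\varepsilon x',\varepsilon z')+t\big)=b(|z'|)-\hat x\cdot x'+o(1).
\end{equation}
\item[(iii)] If a second neckpinch $\{\tilde F=-t\}$ has the same matrix $Q$, then
\begin{equation}\label{power}
|F-\tilde F|\lesssim|X|^{2+\alpha}\qquad\text{for every }\alpha<\gamma:=\min\{1,2/m\}.
\end{equation}
One may take $\gamma=1$ if $F$ and $\tilde F$ are independent of $\theta$, and $\gamma=2$ if they are also even in $x$. If $k=1$, every neckpinch has exactly one parabolic dilate with a prescribed value of $Q$.
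\end{enumerate}
Moreover,
\begin{enumerate}
\item[(iv)] if $k=1$ and $d\ge3$, the exponent $\gamma=2/(d-1)$ is optimal: there is a neckpinch $F$ for which the inequality in \eqref{power} fails for every $\alpha>\gamma$ and every rotationally symmetric $\tilde F$.
\end{enumerate}
\end{theorem}

Compared with the works above, the theorem gives
\begin{enumerate}
\item[1)] all orders of the expansion, on a fixed neighbourhood which contains the cusp and the receding caps;
\item[2)] a complete invariant of nondegenerate singularities modulo errors of power size. Indeed, by \eqref{cusp} no estimate \eqref{power} with $\alpha>0$ can hold when the two matrices differ.
\end{enumerate}
Remarks
\begin{enumerate}
\item[1)] Statement (ii) uses only $N=1$. Larger $N$ give further terms, and no new constants depending on the solution appear. We claim no novelty for the leading terms in (ii).
\item[2)] Rotations in $z$ and the map $x\mapsto-x$ preserve $Q$. By (iii), the two symmetries assumed in \cite{GS} therefore hold for every neckpinch up to $O(|X|^{2+\alpha})$. Exponential decay in $\tau$ of the angular derivatives already appears in \cite{CDS}.
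\item[3)] We do not prove that $\gamma=1$ is optimal in $\R^3$, nor that every $Q$ occurs when $k\ge2$. Degenerate singularities are not treated.
\end{enumerate}

The closest earlier results are the following. For ancient cylindrical flows, Bamler and Lai \cite{BL1} obtained expansions of the rescaled flow to every order in $1/\tau$, governed by a matrix invariant, and in \cite{BL2} they analysed exponentially small differences of two such flows. Our $Q$ is a counterpart of their invariant at a singular point. The idea of subtracting two singular solutions, and removing a mode of size $\tau^{-2}$ by a dilation to get exponential decay, is due to Fermanian Kammerer and Zaag \cite{FZ} for the semilinear heat equation. The bowl was matched to a neck in \cite{AV}, and solitons emerging from a Ricci flow neckpinch were constructed by Angenent, Caputo and Knopf \cite{ACK}.

As in \cite{GS}, we use almost solutions with a slowly varying parameter. We build them for the arrival time, and the parameter depends on the local scale and not on $t$. The single formula \eqref{FN} then covers the neck, the cusp and the caps, and no matching is needed. The comparison with a true solution uses a spectral splitting where $y$ is bounded and the maximum principle elsewhere.

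Section \ref{graph} describes the part of the flow which is a graph, and Section \ref{almost} constructs $F_{N,Q}$. In Section \ref{apriori} we state two a priori estimates, from which Theorem \ref{main} is deduced in Section \ref{proof}. These estimates are proved in Sections \ref{split}--\ref{outer}.

We write $A\lesssim A'$ if $A\le CA'$, where $C$ may depend on the flows and on fixed parameters such as $N$ and $\alpha$. We write $A\simeq A'$ if the reverse bound also holds. All estimates are meant near the origin, or for large $\tau$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^k\times S^m,e^{-|y|^2/4}dy\,d\theta)$.

\section{The Neck as a Graph}\label{graph}
We start from the following known facts.

\begin{theorem}\label{known}
Let $M_t$ be a neckpinch.
\begin{enumerate}
\item[(a)] {\rm(\cite[Theorems 1.2, 1.3]{SX1})} Let $K>0$ and $0<\vartheta<1$. For $t<0$ and large $\tau$, the part of $|t|^{-1/2}M_t$ in the ball of radius $K\sqrt\tau$ is a graph $r=v$. There $v-\sqrt{2m}(1+h/4\tau)$ is $O(\tau^{-1-\vartheta})$ in the Gaussian $H^1$ norm, and $v-(2m+mh/\tau)^{1/2}$ is $O(\tau^{-\vartheta})$ in $C^1$.
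\item[(b)] {\rm(\cite[Theorem 1.1]{SWX}, \cite[Theorem 1.11]{BL2})} The singular point $(0,0)$ is isolated. Near it $M_t=\{F=-t\}$, where $F$ is continuous, and is smooth with $\nabla F\neq0$ and $\cE(F)=0$ away from the origin.
\end{enumerate}
\end{theorem}

It is convenient to work with $w=u^2$. Put
$$p=(p',p'')=\Big(\frac{\nabla_xw}{\sqrt w},\frac{\nabla_\theta w}w\Big),\qquad
P=\begin{pmatrix}\nabla_x^2w&w^{-1/2}\nabla_x\nabla_\theta w\\ w^{-1/2}\nabla_\theta\nabla_xw&w^{-1}\nabla_\theta^2w\end{pmatrix},$$
\begin{equation}\label{H}
\cH(w):=-2m+\tr P-\frac{P(p,p)+2|p'|^2+4|p''|^2}{4+|p|^2}.
\end{equation}
On the graph $r^2=w$, the function $r^2-w$ has gradient $r(-p',2,-p'')$ in an orthonormal frame adapted to $(x,r,\theta)$, and Laplacian $2(m+1)-\tr P$. Its Hessian evaluated on $(-p',2,-p'')$ is $8-2|p''|^2-P(p,p)$. So the tangential trace of its Hessian is $-\cH(w)$. The tangential trace of $\nabla^2F$ on a level set is $1+\cE(F)$. Hence, if the sets $\{F=-t\}$ are graphs $r^2=w$,
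\begin{equation}\label{wt}
\cH(w)=(1+\cE(F))\,\p_tw .
\end{equation}

Define
$$a:=(|x|^2+|t|)^{1/2},\qquad\rho^2:=m\Big(\frac{|x|^2}{L(a)}-2t\Big),$$
$$\cD:=\Big\{(x,t):\ 0<a\le\delta,\ t\le\frac{|x|^2}{4L(a)}\Big\},$$
with $\delta$ small. In $\cD$ we have $|t|\le\rho^2/2$ and $|x|^2\le2L(a)\rho^2$. Consequently $L(\rho)/L(a)\to1$, and $|X|\simeq a$ when $r\simeq\rho$.

Let $F$ be continuous near the origin with $F(0)=0$, and smooth with $\nabla F\ne0$ away from it. We call $F$ \emph{admissible} if $\cE(F)\to0$ at the origin and the following two conditions hold.
\begin{itemize}
\item[(A1)] There is a smooth $w>0$ on $\cD\times S^m$ such that, for $X$ near the origin and $(x,t)\in\cD$, the number $F(X)+t$ has the sign of $r^2-w(x,\theta,t)$. Uniformly as $a\to0$,
$$\rho^{-2}w\to1,\qquad\rho^{i-2}\nabla_x^i\nabla_\theta^jw\to0\quad(i+j\ge1).$$
\item[(A2)] For $t<0$, the function $W(y,\theta,\tau):=w/|t|$ satisfies
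$$\big\|1_{\{|y|\le\sqrt\tau\}}\,(W-2m-mh/\tau)\big\|\lesssim\tau^{-7/4}.$$
\end{itemize}
By \eqref{H} and \eqref{wt}, an admissible function has $\p_tw\to-2m$.

\begin{lemma}\label{adm}
The function $F$ of a neckpinch is admissible.
\end{lemma}
\begin{proof}
Condition (A2) follows from Theorem \ref{known}(a). For (A1) we use pseudolocality, as is done in \cite{SWX}. Let $(x_n,t_n)\to0$ in $\cD$ and $\rho_n=\rho(x_n,t_n)$. After passing to a subsequence, $1+t_n/\rho_n^2\to T\in[\frac12,\frac32]$.

Apply Theorem \ref{known}(a) with $K=2$ at the time $-\rho_n^2$, near $y=x_n/\rho_n$. It shows that $\rho_n^{-1}(M_{-\rho_n^2}-(x_n,0))$ converges in $C^1_{loc}$ to the round cylinder with squared radius
$$2m+\lim\frac{m|x_n|^2}{\rho_n^2L(\rho_n)}=1+2mT .$$
By pseudolocality \cite[Theorem 1.5]{INS} and the interior estimates of \cite{EH}, applied on successive short time intervals, the rescaled flows converge locally smoothly to the flow of this cylinder at all later times before its extinction. After time $T$, which corresponds to $t_n$, its radius is $1$.

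Thus, for small $(x,t)\in\cD$, the part of $M_t$ over $x$ with $r\le2\rho$ is exactly one graph $r^2=w$. The limits in (A1) hold, and $\p_tw\to-2m$. It remains to check the sign of $F+t$. Points near the origin with $r^2>w$ were crossed by these graphs at earlier times, so $F+t>0$ there. For $r^2<w$ the function $F+t$ has no zero, and it is negative because $\p_rF=-2r/\p_tw>0$ on the graph.
\end{proof}

Finally, let $F$ and $\tilde F$ be admissible and put $\psi:=\tilde w-w$. By \eqref{wt},
\begin{equation}\label{lin}
\p_t\psi=\cK\psi+e,\qquad\cK:=\int_0^1\cH'(w+\vartheta\psi)\,d\vartheta .
\end{equation}
Here $|e|\lesssim|\cE(F)|+|\cE(\tilde F)|$, each term being evaluated on its own graph. By \eqref{H} and (A1),
\begin{equation}\label{K}
\cK=\Delta_x+\rho^{-2}\Delta_\theta+\sum_{i+j\le2}\rho^{i-2}c_{ij}\cdot\nabla_x^i\nabla_\theta^j ,
\end{equation}
where $c_{ij}$, $\rho\nabla_xc_{ij}$ and $\nabla_\theta c_{ij}$ tend to zero uniformly as $a\to0$.

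\section{Almost Solutions of Arbitrary Order}\label{almost}
We use an auxiliary variable $\eta\in\R^k$, which will stand for $Bx$. Let $\cS$ be the algebra of smooth functions of $(\eta,z)\in\R^{d+1}\setminus\{0\}$ which are homogeneous of degree $0$, even in $\eta$ and radial in $z$. Where $r>0$ we regard them as functions of $\sigma:=\eta/r$. Fix a smooth positive function $\nu$ of $(|\eta|,r)$, homogeneous of degree $1$, with $\nu=r$ for $|\eta|\le r$ and $\nu=|\eta|$ for $r\le|\eta|/2$.

\begin{lemma}\label{ode}
\begin{enumerate}
\item[(a)] The function $g_0:=b'(\xi)/\xi$, where $\xi=r/|\eta|$, is a positive element of $\cS$, and $g_0=1/m-|\sigma|^2+O(|\sigma|^4)$.
\item[(b)] Let $\beta:=|\eta|^2/(|\eta|^2+r^2g_0^2)$. For every $f\in\cS$ there is a unique $g\in\cS$ with $\p_r(r\beta g)+mg=f$.
\item[(c)] For every $g\in\cS$ there are a symmetric matrix $\Gamma$ and a function $G\in\nu^2\cS$, both linear in $g$, such that $G/r^2=\frac12g|_{\sigma=0}+O(|\sigma|^4)$ and
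\begin{equation}\label{Gg}
\p_rG-\tfrac12(\eta\cdot\Gamma\eta)\,\p_r\log\nu=rg .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
We use twice the following consequence of variation of constants: if $Y'=-\kappa Y+O(\xi^{-n})$ and $\kappa\ge1$ for large $\xi$, then $Y=O(\xi^{-n})$.

(a) The function $b$ is smooth, even and strictly convex, and $\varphi:=b'$ satisfies $\varphi=\xi/m-1/\xi+O(\xi^{-2})$; see \cite{AW,CSS}. Equation \eqref{bowl} reads $\varphi'=(1+\varphi^2)(1-m\varphi/\xi)$. For $\varphi=\xi g(\epsilon)$ with $\epsilon=\xi^{-2}$ it becomes
$$mg=1-\epsilon\,\frac{g-2\epsilon g'}{\epsilon+g^2}.$$
This determines a formal series $g=1/m-\epsilon+\cdots$. A long enough truncation gives a function $\varphi_n$ which solves the equation for $\varphi$ up to $O(\xi^{-n})$. Then $Y=\varphi-\varphi_n$ satisfies $Y'=-\kappa Y+O(\xi^{-n})$ with
$$\kappa=m(1+\varphi^2)/\xi-(\varphi+\varphi_n)(1-m\varphi_n/\xi)=\xi/m+O(1/\xi).$$
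So $Y=O(\xi^{-n})$. Differentiating the equation gives $Y^{(i)}=O(\xi^{C_i-n})$ with $C_i$ independent of $n$. As $n$ is arbitrary, $g$ is smooth up to $\epsilon=0$, and (a) follows.

(b) By homogeneity take $|\eta|=1$. Then $Y=r\beta g$ must solve
\begin{equation}\label{Y}
\p_rY=-\frac mr\big(1+b'(r)^2\big)Y+f .
\end{equation}
With $J(r):=m\int_0^rb'(\xi)^2\xi^{-1}d\xi$, the only solution bounded at $r=0$ is given by
$$\beta g=e^{-J(r)}\int_0^1\vartheta^me^{J(\vartheta r)}f(\eta,\vartheta z)\,d\vartheta .$$
This is smooth for $\eta\ne0$ and has the required symmetries.

Near $\eta=0$ the equation reads $mg+(1-\sigma\cdot\nabla_\sigma)(\beta g)=f$. Since $\beta=O(|\sigma|^2)$, it has an even formal power series solution. By Borel's lemma some element of $\cS$ has this Taylor series. After subtracting it we may assume that $f$ vanishes to infinite order at $\sigma=0$. By \eqref{Y}, the function $Y$ and its derivatives along $|\eta|=1$ then decay faster than any power of $r$. By the equation, so do their $r$-derivatives. Hence $g$ extends smoothly by zero to $\sigma=0$.

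(c) Let $\Gamma:=-\nabla_\sigma^2g(0)$ and $\tilde g:=g-g(0)+\frac12(\eta\cdot\Gamma\eta)r^{-1}\p_r\log\nu$. Then $\tilde g\in\cS$ and $\tilde g=O(|\sigma|^4)$. Put
$$G:=\frac{g(0)}2r^2-\int_r^\infty r'\tilde g(\eta/r')\,dr'=r^2\Big(\frac{g(0)}2-\int_0^1\vartheta^{-3}\tilde g(\vartheta\sigma)\,d\vartheta\Big).$$
The first expression gives \eqref{Gg} and smoothness at $r=0$. The second gives smoothness and the stated expansion at $\eta=0$.
\end{proof}

For $g=g_0$, part (c) yields
\begin{equation}\label{G0}
\Gamma_0=2I,\qquad G_0=|\eta|^2\Big(b\big(r/|\eta|\big)+\log\frac\nu{|\eta|}-c_m\Big).
\end{equation}
Let $G=\sum_{j\le N}G_j(B;\eta,z)$ and $\Gamma=\sum_{j\le N}\Gamma_j(B)$. Here $G_j$ and $\Gamma_j$ are homogeneous polynomials of degree $j$ in a symmetric matrix $B$, with values in $\nu^2\cS$ and in the symmetric matrices respectively. They are chosen below. Suppose that $B(s)$ is a small invertible solution of
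\begin{equation}\label{Bode}
s\frac{dB}{ds}=B\,\Gamma(B)B,
\end{equation}
and define $s$, $\eta$ and $F$ as functions of $X\ne0$ by
\begin{equation}\label{ansatz}
s=\nu(B(s)x,z),\qquad\eta=B(s)x,\qquad F=-\tfrac12x\cdot Bx+G(B;\eta,z).
\end{equation}
The function $\log s-\log\nu(B(s)x,z)$ has derivative $1+O(|B|)$ with respect to $\log s$. So the first equation has a unique small solution, which is smooth in $X$.

Introduce the operators $\nabla^0:=(B\nabla_\eta,\nabla_z)$ and $\cT:=B\Gamma B\cdot\p_B+B\Gamma\eta\cdot\nabla_\eta$. For any function $K(B,\eta,z)$ the chain rule gives
\begin{equation}\label{chain}
\nabla K=\nabla^0K+(\cT K)\nabla\log s,\qquad\nabla\log s=\frac{\nabla^0\log\nu}{1-\cT\log\nu}.
\end{equation}
Also,
\begin{equation}\label{gradF}
\nabla F=(-\eta,0)-\tfrac12(\eta\cdot\Gamma\eta)\nabla\log s+\nabla G .
\end{equation}
At $B=0$ the right-hand side equals $(-\eta,g_0z)\ne0$. Applying \eqref{chain} once more, we see that $\cE(F)$ is a smooth function of $B$ near $0$ with values in $\cS$. Let $\cE_j$ be the term of degree $j$ in its Taylor series.

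The operators $\cT$ and $\nabla_x$ raise the degree in $B$ by at least one, and $\nabla_z$ does not lower it. So at $B=0$ only the $zz$ block of $\nabla^2F$ survives. Therefore
\begin{equation}\label{E0}
\cE_0=\p_r\Big(|\eta|\arctan\frac{rg_0}{|\eta|}\Big)+mg_0-1,
\end{equation}
which vanishes by \eqref{bowl}. For $j\geq1$, let $(G_j,\Gamma_j)$ be associated with a polynomial $g_j$ by Lemma \ref{ode}(c). For the same reason this pair does not affect degrees below $j$. In degree $j$ it only adds $(0,g_jz)$ to $\nabla F$, and the $z$-derivative of $g_jz$ to the $zz$ block of $\nabla^2F$. Linearizing \eqref{E0} we obtain
$$\cE_j=\p_r(r\beta g_j)+mg_j-f_j,$$
where $f_j$ has coefficients in $\cS$ and is determined by $g_0,\dots,g_{j-1}$. We define $g_j$ recursively by $\cE_j=0$, using Lemma \ref{ode}(b). Then
\begin{equation}\label{defect}
\cE(F)=O(|B|^{N+1}).
\end{equation}

Next we compute the first coefficients. For a function of $(x,r)$,
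$$\cE(F)+1=\Delta_xF+\frac mrF_r+\frac{F_{rr}|\nabla_xF|^2-2F_r\nabla_xF\cdot\nabla_xF_r-\nabla_x^2F(\nabla_xF,\nabla_xF)}{F_r^2+|\nabla_xF|^2}.$$
Where $|\sigma|<1$ we have $s=r$ and $G=r^2(\bar g(B)/2+O(|\sigma|^4))$, for a polynomial $\bar g$ with $\bar g(0)=1/m$. Dropping terms of order $|B|^2$, we find
$$F_r/r=\bar g-\tfrac12\sigma\cdot\Gamma\sigma+O(|\sigma|^4),\qquad\nabla_xF/r=-\sigma+O(|\sigma|^3),$$
$$F_{rr}=\bar g+O(|\sigma|^2),\qquad\nabla_xF_r=-2B\sigma+O(|\sigma|^3),\qquad\nabla_x^2F=-B.$$
Thus \eqref{defect} implies
$$-\tr B+m\bar g-\frac m2\sigma\cdot\Gamma\sigma+\frac{|\sigma|^2}{\bar g}+(m^2-4m)\,\sigma\cdot B\sigma=1+O(|B|^2+|\sigma|^4).$$
Comparing coefficients gives
\begin{align}
G&=\frac{r^2}{2m}\big(1+\tr B+O(|B|^2+|\sigma|^4)\big),\label{G1}\\
\Gamma&=2(1-\tr B)I+2(m-4)B+O(|B|^2).\label{Gamma1}
\end{align}

In the variable $\lambda=L(s)$, Equation \eqref{Bode} reads $dB^{-1}/d\lambda=\Gamma(B)/2$. Write $B^{-1}=(\lambda+(m-k-4)\log\lambda)I+Q+Z$. The solutions with $Z\to0$ are the solutions of
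\begin{equation}\label{Z}
Z(\lambda)=-\int_\lambda^\infty\Big[\frac12\Gamma(B)-\Big(1+\frac{m-k-4}{\lambda'}\Big)I\Big]d\lambda' .
\end{equation}
For $|Z|\le1$, \eqref{Gamma1} shows that the integrand is $O(\lambda'^{-2}\log\lambda')$, with Lipschitz constant $O(\lambda'^{-2})$ in $Z$. By contraction, \eqref{Z} has a unique solution for large $\lambda$, and \eqref{Basym} holds. With this $B$, Equation \eqref{ansatz} defines $F_{N,Q}$. Note that $s\simeq r+|x|/\lambda$, and hence $\lambda/L(|X|)\to1$.

\begin{lemma}\label{model}
Let $L=L(|X|)$.
\begin{enumerate}
\item[(a)] $F_{N,Q}$ is admissible, $|F_{N,Q}|\lesssim|X|^2$, and $|\cE(F_{N,Q})|\lesssim L^{-N-1}$.
\item[(b)] If $N'>N$, then $|F_{N',Q}-F_{N,Q}|\lesssim(r^2+|x|^2/L)L^{-N-1}$.
\item[(c)] If $N,N'\ge2$, the associated functions $W$ satisfy, for bounded $y$,
$$W_{N',Q'}-W_{N,Q}=-m\tau^{-2}h_{Q'-Q}+o(\tau^{-2}).$$
\end{enumerate}
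\end{lemma}
\begin{proof}
(a) The bound on $\cE$ is \eqref{defect}. By \eqref{gradF}, $\nabla F\neq0$, and $F_r=r(g_0+O(|B|))>0$ for $r>0$. Since $G_0=r^2/2m+O(|\eta|^2)$,
$$F=\frac{r^2}{2m}-\frac{|x|^2}{2L}+o\Big(r^2+\frac{|x|^2}L\Big).$$
So for $(x,t)\in\cD$ the function $F+t$ changes sign exactly once in $r$, at a value $r=u$ with $u/\rho\to1$.

On this graph $|\sigma|\lesssim L^{-1/2}$ and $s=r$. The gradient $\nabla_xu=-\nabla_xF/F_r$ is a smooth function of $(B,\sigma)$ vanishing at $(0,0)$. This class of functions is preserved by $r\nabla_x=B\nabla_\sigma$ and by $r\p_r=\cT-\sigma\cdot\nabla_\sigma$. It is therefore preserved by the derivative $u\nabla_x$ along the graph. Thus $u^{i-1}\nabla_x^iu\to0$ for all $i\ge1$, which gives (A1).

For $t<0$ and $|y|\le\sqrt\tau$ we have $W\simeq1$ and $B=I/\tau+O(\tau^{-2}\log\tau)$. By \eqref{G1}, the equation $F=-t$ gives $W=2m+mh/\tau+O(\langle y\rangle^2\tau^{-2}\log\tau)$. This implies (A2).

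(b) The two integrands in \eqref{Z} differ by $O(\lambda^{-N-1})$. So the functions $Z$ differ by $O(\lambda^{-N})$, and the functions $B(\cdot)$ by $O(\lambda^{-N-2})$. Since $|x|\lesssim\lambda s$, the two values of $\log s$ at a point $X$ differ by $O(\lambda^{-N-1})$. The values of $B$ at $X$ then differ by $O(\lambda^{-N-2})$, and those of $\eta$ by $O(s\lambda^{-N-1})$. By \eqref{ansatz}, $F$ changes by $O(|x|^2\lambda^{-N-2}+s^2\lambda^{-N-1})$.

(c) By (b) we may take $N'=N$. For $|x|\lesssim r$ we have $s=r$ and $|\sigma|\lesssim1/\lambda$. Put $S=Q'-Q$. By \eqref{Basym}, replacing $Q$ by $Q'$ changes $B$ by $-\lambda^{-2}(S+o(1))$. By \eqref{G1}, it changes $F$ by
$$\lambda^{-2}\Big(\frac12x\cdot Sx-\frac{r^2}{2m}\tr S+o(r^2)\Big).$$
The claim follows, because $\p F/\p(r^2)\to1/2m$ and $\lambda/\tau\to1$.
\end{proof}

\section{A priori Estimates for Differences}\label{apriori}
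In this section $F$ and $\tilde F$ are admissible and $L=L(|X|)$. The first estimate compares them where $y$ is bounded.

\begin{proposition}\label{inner}
Suppose $|\cE(F)|+|\cE(\tilde F)|\lesssim L^{-n}$ with $n\ge4$. Then there is a symmetric matrix $S$ such that
\begin{equation}\label{S}
\tau^2(\tilde W-W)\to h_S\qquad\text{in }L^2_{loc}.
\end{equation}
If $S=0$, then $|\tilde W-W|\lesssim\tau^{1-n}$ on bounded sets. If $S=0$ and $\cE(F)=\cE(\tilde F)=0$, then $|\tilde W-W|\lesssim e^{-\alpha\tau/2}$ on bounded sets for all $\alpha<\gamma$, with $\gamma$ as in Theorem \ref{main}(iii).
\end{proposition}

The second estimate carries such bounds to a full neighbourhood of the singular point.

\begin{proposition}\label{spread}
Let $\omega(R)=L(R)^{-n}$ with $n\ge5$, or $\omega(R)=R^\alpha$ with $0<\alpha<2$. Suppose that
$$-F\lesssim|X|^2,\qquad|\cE(F)|+|\cE(\tilde F)|\lesssim\omega(|X|),$$
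and that $|\tilde W-W|\lesssim\omega(e^{-\tau/2})$ on each bounded set. Then
\begin{equation}\label{spreadest}
|\tilde F-F|\lesssim|X|^2L^5\omega(|X|).
\end{equation}
\end{proposition}

Proposition \ref{inner} is proved in Sections \ref{split} and \ref{innerproof}, and Proposition \ref{spread} in Section \ref{outer}.

\section{Proof of Theorem \ref{main}}\label{proof}
\emph{Statement (i).} By Lemmas \ref{adm} and \ref{model}(a), Proposition \ref{inner} applies to the pair $(F_{3,0},F)$ and gives a matrix $S$. Set $Q:=-S/m$. By Lemma \ref{model}(c), the limit \eqref{S} for the pair $(F_{N,Q},F)$ vanishes for every $N\ge3$. Hence
\begin{equation}\label{WN}
|W-W_{N,Q}|\lesssim\tau^{-N}\quad\text{on bounded sets.}
\end{equation}
For $N\ge5$, Proposition \ref{spread} now gives $|F-F_{N,Q}|\lesssim|X|^2L^{5-N}$. Using this with $N+7$ in place of $N$, together with Lemma \ref{model}(b), we obtain \eqref{exp} for every $N\geq1$.

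\medskip
\emph{Statement (ii).} We use \eqref{exp} with $N=1$. By \eqref{Basym},
\begin{equation}\label{xBx}
(\hat x\cdot B\hat x)^{-1}=\lambda+(m-k-4)\log\lambda+\hat x\cdot Q\hat x+O(\lambda^{-1}\log\lambda).
\end{equation}
On $M_0$ we have $r^2\simeq|x|^2/L$ by (A1), so $s=r$ and $|\sigma|^2\lesssim1/L$. Equations \eqref{exp} and \eqref{G1} give $m\,x\cdot Bx=r^2(1+\tr B+O(L^{-2}))$. Hence
$$m|x|^2/r^2=(\hat x\cdot B\hat x)^{-1}+k+O(1/L).$$
It follows that $\lambda=L+\log(|x|^2/r^2)=L+\log(L/m)+O(L^{-1}\log L)$, where $L=L(|x|)$. Substituting this into \eqref{xBx} proves \eqref{cusp}. Formula \eqref{cusp} also shows that $Q$ is unique.

On $\{r=0\}$ we have $s=|\eta|$, and \eqref{exp} and \eqref{G0} give
$$-F(x,0)=\tfrac12x\cdot Bx+c_m|Bx|^2+O(|x|^2\lambda^{-3}).$$
This is positive and tends to zero with $x$, so it takes every small value $t>0$ on every ray. At such a point
$$|x|^2/2t=(\hat x\cdot B\hat x)^{-1}-2c_m+O(1/\lambda),\qquad s^2=\frac{2t}\lambda\Big(1+O\Big(\frac{\log\lambda}\lambda\Big)\Big).$$
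Thus $\lambda=\tau+\log(\tau/2)+O(\tau^{-1}\log\tau)$, and \eqref{xBx} yields \eqref{tip}.

Within distance $O(\varepsilon)$ of the tip we have $s\simeq\varepsilon$ and $\eta=\varepsilon(\hat x+o(1))$. There $\nabla F_{1,Q}=(-\eta,g_0z)+o(\varepsilon)$ by \eqref{gradF}, and $F-F_{1,Q}=o(\varepsilon^2)$ by \eqref{exp}. Integration gives \eqref{cap}.

\medskip
\emph{Statement (iii).} Both flows satisfy \eqref{WN} with the same $Q$, so the limit \eqref{S} for $(F,\tilde F)$ is zero. By (i), $|F|\lesssim|X|^2$. Propositions \ref{inner} and \ref{spread} give $|F-\tilde F|\lesssim|X|^{2+\alpha}L^5$ for all $0<\alpha<\gamma$. Since the range of $\alpha$ is open, this implies \eqref{power}. By \eqref{cusp}, the dilate $c^2F(X/c)$ has the matrix $Q+2(\log c)I$. This proves the assertion for $k=1$.

\medskip
\emph{Statement (iv).} Here $k=1$ and $m\ge2$. We use two known facts. First, there is a closed, even, rotationally symmetric dumbbell whose first singularity is a single neckpinch at $(0,0)$ (\cite[Theorem 1.2]{CDS}; see also \cite[Theorem 1.5]{SX2}). Second, the flow of any $C^2$-close initial surface has exactly one singular point near $(0,0)$, and this point is nondegenerate (\cite[Theorem 1.5]{CDS}; see also \cite[Theorem 1.3]{SX2}).

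Let $U_0$ be a defining function for the dumbbell which has its symmetries and is constant outside a compact set. Let $\chi\geq0$ be a cutoff with the same symmetries, equal to $1$ near the dumbbell. Let $U$ solve the level set equation with initial value
$$U_0-\epsilon\chi\,(z_1^2-z_2^2),\qquad 0<\epsilon\ll1,$$
and let $M_t$ be its zero set. This flow is invariant under all coordinate reflections. So its singular point lies at $X=0$, and its axis is a coordinate axis.

The axis is the $x$-axis. Indeed, the dumbbell leaves the plane $\{x=0\}$ at the singular time, so $M_t$ leaves it at a nearby time. At regular points $M_t$ crosses this plane orthogonally, by symmetry. Hence it can leave only at the singular point. By (ii), this would be impossible if the axis lay in the plane. After a time shift, $M_t=\{F=-t\}$ is therefore a neckpinch.

Let $\iota$ exchange $z_1$ and $z_2$. On the boundary of the wedge $\{z_1>|z_2|\}$ we have $U=U\circ\iota$ by symmetry. Inside the wedge $U\le U\circ\iota$ initially, and this persists by the comparison principle \cite{CGG}. So $M_t$ lies on one side of $\iota M_t$ in the wedge.

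Suppose the two surfaces touch in the open wedge at some time $t<0$. By the strong maximum principle they coincide near the contact point, at that time and slightly earlier. Being connected and analytic, they then coincide entirely at those times. Continuing backwards, we find that the initial surface is $\iota$-invariant, which is false. Consequently, for one choice of sign, $\Psi:=\pm(W-W\circ\iota)$ is positive where $\theta_1>|\theta_2|$.

By \eqref{lin} and \eqref{K}, $\Psi$ solves a homogeneous linear parabolic equation. Its coefficients converge locally uniformly to those of $\p_\tau-\cL$, where
\begin{equation}\label{L}
\cL:=\Delta_y-\tfrac12y\cdot\nabla_y+\tfrac1{2m}\Delta_\theta+1 .
\end{equation}
The function $\theta_1^2-\theta_2^2$ vanishes on the boundary of $\R\times\{\theta_1>|\theta_2|\}$ and is an eigenfunction of $-\cL$ with eigenvalue $1/m$. Fix $\mu>1/m$. Cutting this function off in the Rayleigh quotient, we find a smooth domain $\Omega\Subset\R\times\{\theta_1>|\theta_2|\}$ whose principal Dirichlet eigenvalue $\mu_1$ is less than $\mu$. Let $\varphi>0$ be the eigenfunction. With $\nabla$ the gradient on the cylinder,
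$$(\cL+\mu)(\varphi+\epsilon'\varphi^2)=(\mu-\mu_1)\varphi+\epsilon'(\mu-2\mu_1-1)\varphi^2+2\epsilon'|\nabla\varphi|^2 .$$
For small $\epsilon'>0$ this is positive on $\overline\Omega$, by Hopf's lemma. So for large $\tau$ the function $e^{-\mu\tau}(\varphi+\epsilon'\varphi^2)$ is a subsolution of the equation for $\Psi$. It follows that $\Psi\gtrsim e^{-\mu\tau}$ at any fixed point of $\Omega$.

Since $\p_tw\to-2m$, this means that $|F-F\circ\iota|\gtrsim|X|^{2+2\mu}$ along a curve ending at the origin. If $\tilde F$ is rotationally symmetric and $|F-\tilde F|\lesssim|X|^{2+\alpha}$, then $|F-F\circ\iota|\lesssim|X|^{2+\alpha}$, so $\alpha\le2\mu$. Letting $\mu\downarrow1/m$ gives $\alpha\le2/m=\gamma$. \hfill$\square$

\section{Spectral Splitting and Effective Equations}\label{split}
Let $F$ and $\tilde F$ be as in Proposition \ref{inner}, and put $\Psi:=\tilde W-W$. In the collapse variables \eqref{lin} becomes
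$$\p_\tau\Psi=\big(\hat\cK-\tfrac12y\cdot\nabla_y+1\big)\Psi+e,\qquad\hat\cK=\int_0^1\cH'(W+\vartheta\Psi)\,d\vartheta .$$
The operator $\hat\cK$ has the form \eqref{K}, with $x$ replaced by $y$ and $\rho^2$ by $\hat\rho^2=2m+m|y|^2/L(a)$. Note that $a\to0$ uniformly on $\{|y|\le8\tau\}$.

Fix a smooth function $0\le\chi\le1$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi_j:=\chi(|y|/j\tau)$, and define
$$\phi:=\chi_1\Psi,\qquad\cV:=\chi_2\big(\hat\cK-\Delta_y-\tfrac1{2m}\Delta_\theta\big).$$
The terms produced by the cutoff $\chi_1$ are polynomially bounded and supported in $|y|\ge\tau$. Therefore, with $\cL$ as in \eqref{L},
\begin{equation}\label{phi}
\p_\tau\phi=(\cL+\cV)\phi+f,\qquad\|f\|\lesssim\sup_{|y|\le2\tau}|e|+e^{-\tau^2/9}\lesssim\tau^{-n}.
\end{equation}

The operator $\cL$ is self-adjoint. Its eigenfunctions are products of Hermite polynomials of degree $j$ and spherical harmonics of degree $l$, with eigenvalues
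$$1-\frac j2-\frac{l(l+m-1)}{2m}.$$
Its kernel is spanned by the functions $h_S$ and $y_i\theta_j$. Its largest negative eigenvalue is $-\min\{1/2,1/m\}$. On functions independent of $\theta$ the largest negative eigenvalue is $-1/2$, and on those which are also even it is $-1$. In all three cases it equals $-\gamma/2$. We write
$$\phi=\phi_++\phi_0+\phi_-,\qquad\phi_0=\phi_q+\phi_{rot},$$
according to the sign of the eigenvalue and to the two parts of the kernel. We shall use the standard inequality
\begin{equation}\label{hardy}
\||y|\varphi\|\lesssim\|\nabla_y\varphi\|+\|\varphi\| .
\end{equation}

\begin{lemma}\label{V}
Let $\cV_1:=-y\cdot\nabla_y-\frac h{4m}\Delta_\theta$. For every fixed polynomial $\varphi$ in $(y,\theta)$,
$$\|\cV\varphi-\tau^{-1}\cV_1\varphi\|\lesssim\tau^{-5/3},\qquad\|\cV^*\varphi\|\lesssim\tau^{-1}.$$
\end{lemma}
\begin{proof}
Let $E:=\chi_4(W+\vartheta\Psi-2m-mh/\tau)$. By (A1), $E$ and each of its derivatives are $O(\langle y\rangle^2)$, so all Gaussian Sobolev norms of $E$ are bounded. By (A2), $\|E\|\lesssim\tau^{-7/4}$. Interpolation and \eqref{hardy} give
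\begin{equation}\label{Esmall}
\|\langle y\rangle^i\nabla^jE\|\lesssim\tau^{-5/3}\qquad\text{for all }i,j .
\end{equation}
By \eqref{H}, up to terms which are at least cubic in the derivatives of $W$,
$$\cH(W)=-2m+\Delta_yW+\frac{\Delta_\theta W}W-\frac{|\nabla_yW|^2}{2W}-\frac{|\nabla_\theta W|^2}{W^2}.$$
Hence the derivative of $\cH'(2m+\epsilon mh)$ at $\epsilon=0$ is $\cV_1$.

For $W\ge m$, the coefficients of $\cH'(W)$ are smooth functions of the $2$-jet of $W$, and all their derivatives grow at most polynomially. Expand them at the constant $2m$. On $|y|\le2\tau$, the coefficients of $\cV-\tau^{-1}\cV_1$ and their first two derivatives are then bounded by
$$C\langle y\rangle^C\Big(\tau^{-2}+\int_0^1\sum_{j\le4}|\nabla^jE|\,d\vartheta\Big).$$
Elsewhere they are polynomially bounded. Both claims now follow from \eqref{Esmall}, the second after integrating by parts.
\end{proof}

\begin{lemma}\label{gap}
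Let $0<\mu<\gamma/2$. For large $\tau$, $\langle(\cL+\cV)\phi_-,\phi_-\rangle\le-\mu\|\phi_-\|^2$.
\end{lemma}
\begin{proof}
Put $\kappa:=\chi_2\hat\rho^{-2}+(1-\chi_2)/2m$ and
$$D_\tau(\varphi):=\|\nabla_y\varphi\|^2+\|\kappa^{1/2}\nabla_\theta\varphi\|^2 .$$
Integrate the second order terms of \eqref{K} by parts, doing so in $\theta$ for the mixed term. Since $\chi_2\hat\rho^{-2}\le\kappa$, inequality \eqref{hardy} gives
$$\langle(\cL+\cV)\varphi,\varphi\rangle\le(1+o(1))\|\varphi\|^2-(1-o(1))D_\tau(\varphi).$$
If the lemma fails along a sequence $\tau_i\to\infty$, then $\varphi_i=\phi_-/\|\phi_-\|$ satisfies $\limsup D_{\tau_i}(\varphi_i)\le1+\mu$. Now $\kappa\to1/2m$ locally uniformly, so $\varphi_i$ is bounded in $H^1_{loc}$. By \eqref{hardy}, $\||y|\varphi_i\|$ is bounded as well. A subsequence therefore converges strongly in the Gaussian $L^2$ space.

The limit $\varphi$ is a unit vector in the negative spectral subspace of $\cL$ and has the symmetries of $\phi$. By lower semicontinuity, $\|\nabla_y\varphi\|^2+\frac1{2m}\|\nabla_\theta\varphi\|^2\le1+\mu$. On that subspace the left-hand side is at least $1+\gamma/2$, a contradiction.
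\end{proof}

Let $\Pi_0$ be the projection onto the kernel of $\cL$. We have $\cV_1h_S=-2h_S-4\tr S$ and $\cV_1(y_i\theta_j)=(h/4-1)y_i\theta_j$. The function $hy_i-4y_i$ is a sum of Hermite polynomials of degree three. Hence
$$\Pi_0\cV_1h_S=-2h_S,\qquad\Pi_0\cV_1(y_i\theta_j)=0 .$$
Projecting \eqref{phi} and using Lemmas \ref{V} and \ref{gap}, we obtain the effective equations
\begin{align}
\|\p_\tau\phi_+-\cL\phi_+\|&\lesssim\tau^{-1}\|\phi\|+\|f\|,\label{plus}\\
\|\p_\tau\phi_0+2\tau^{-1}\phi_q\|&\lesssim\tau^{-5/3}\|\phi_0\|+\tau^{-1}\|\phi_++\phi_-\|+\|f\|,\label{zero}\\
\p_\tau\|\phi_-\|+\mu\|\phi_-\|&\lesssim\tau^{-1}\|\phi_++\phi_0\|+\|f\|.\label{minus}
\end{align}
Derivatives of norms are understood almost everywhere.

\section{Proof of Proposition \ref{inner}}\label{innerproof}
Suppose that $\|\phi\|\lesssim\tau^{-q}$ with $5/3\le q\le n-1$. By (A1) and (A2), this holds for $q=5/3$. Integrating \eqref{plus} backwards from infinity and \eqref{minus} forwards gives $\|\phi_\pm\|\lesssim\tau^{-q-1}$. Put $q':=\min\{q+2/3,\,n-1\}$, and note that $q'>2$. By \eqref{zero},
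$$\|\p_\tau\phi_{rot}\|\lesssim\tau^{-q'-1},\qquad\|\p_\tau(\tau^2\phi_q)\|\lesssim\tau^{1-q'} .$$
Both right-hand sides are integrable, and $\phi_{rot}\to0$. So there is a symmetric $S$ with
$$\|\phi-\tau^{-2}h_S\|\lesssim\tau^{-q'} .$$
This proves \eqref{S}. If $S=0$, we may replace $q$ by $q'$ and repeat. After finitely many steps, $\|\phi\|\lesssim\tau^{1-n}$.

Now let $S=0$ and $e=0$. Then $\|\phi\|$ decays faster than every power of $\tau$, and $\|f\|\lesssim e^{-\tau^2/9}$. We use a variant of the ODE argument of Merle and Zaag \cite{MZ}. Put $Y_1:=\|\phi_++\phi_0\|$ and $Y_2:=\|\phi_-\|+e^{-2\tau}$. Since $\mu<1$, \eqref{plus}--\eqref{minus} give, for large $\tau$,
$$Y_1'\ge-\frac C\tau(Y_1+Y_2),\qquad Y_2'\le-\mu Y_2+\frac C\tau Y_1 .$$
For $\tau\ge3C/\mu$ it follows that $(Y_1-Y_2)'\ge-\frac{2C}\tau(Y_1-Y_2)$. So $\tau^{2C}(Y_1-Y_2)$ is nondecreasing. It tends to zero, and hence $Y_1\le Y_2$. Then $Y_2'\le-(\mu-C/\tau)Y_2$. As $\mu<\gamma/2$ is arbitrary, $\|\phi\|\lesssim e^{-\alpha\tau/2}$ for all $\alpha<\gamma$.

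On bounded sets the equation for $\Psi$ is uniformly parabolic, and its coefficients and their spatial derivatives are bounded. Interior estimates turn these $L^2$ bounds into the stated uniform ones. \hfill$\square$

\section{Proof of Proposition \ref{spread}}\label{outer}
We first show that $\psi=\tilde w-w$ satisfies
\begin{equation}\label{psi}
|\psi|\lesssim a^2L(a)\,\omega(a)\qquad\text{for }(x,t)\in\cD,\quad t\le|x|^2/L(|x|)^2 .
\end{equation}
The source term in \eqref{lin} obeys $|e|\lesssim\omega(a)$.

\medskip
\emph{Step 1: times $t\le0$.} For any fixed $K\geq1$, \eqref{psi} holds on $|x|\le K\sqrt{-t}$ by assumption. On the region $K\sqrt{-t}\le|x|\le\delta_1$ consider
$$\Lambda:=\frac{|x|^4\omega(|x|)}{\rho_0^2},\qquad\rho_0^2:=\frac{|x|^2}{L(|x|)}-t\simeq\rho^2 .$$
We have $\p_t\Lambda=\Lambda/\rho_0^2$ and $|\nabla_x^i\Lambda|\le C|x|^{-i}\Lambda$ for $i=1,2$, with $C$ independent of $K$. Also $\rho_0^2/|x|^2\le K^{-2}+1/L(\delta_1)$. If $K$ is large and $\delta_1$ is small, \eqref{K} therefore gives
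$$(\p_t-\cK)\Lambda\ge\frac\Lambda{2\rho_0^2}\ge\omega(|x|),\qquad|x|^2\omega(|x|)\le\Lambda\le|x|^2L(|x|)\,\omega(|x|).$$
On the boundary $|x|=K\sqrt{-t}$ we have $|\psi|\lesssim\Lambda$ by assumption. The same holds on $|x|=\delta_1$, where $\Lambda$ is bounded below. The maximum principle, applied up to any negative time, gives $|\psi|\lesssim\Lambda$ with a uniform constant. By continuity, \eqref{psi} holds for $t\le0$.

\medskip
\emph{Step 2: short positive times.} Let $R$ be small, $L=L(R)$ and $t_R:=R^2/L^2$. The region $R/2\le|x|\le2R$, $0\le t\le t_R$ lies in $\cD$, and $\rho^2\simeq R^2/L$ there. Consider
$$\Lambda:=R^2L\,\omega(R)\,e^{C_1t/t_R}\cosh\frac{2L(|x|-R)}R .$$
Since $|\nabla_x^i\Lambda|\lesssim(L/R)^i\Lambda$, \eqref{K} gives $|\cK\Lambda|\lesssim\Lambda/t_R$. For a large $C_1$, independent of $R$, we get $(\p_t-\cK)\Lambda\ge\Lambda/t_R\ge\omega(R)$.

At $t=0$ we have $|\psi|\lesssim\Lambda$ by Step 1. On the lateral boundary the hyperbolic cosine is at least $R^{-2}/2$, so $\Lambda\gtrsim\omega(R)\ge R^2\gtrsim|\psi|$. Hence $|\psi|\lesssim\Lambda$ throughout. Taking $|x|=R$ completes the proof of \eqref{psi}.

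\medskip
\emph{Step 3: passing to $F$.} Suppose that $X\neq0$ and that $t:=-F(X)$ satisfies $t\le|x|^2/L(|x|)^2$. By (A1), $F>0$ on $\{x=0,\ z\neq0\}$, so $(x,t)\in\cD$. Hence $r^2=w(x,\theta,t)$ and $a\simeq|X|$. Put $t':=t+|\psi(x,\theta,t)|$. By \eqref{psi}, $|\psi|=o(a^2/L(a))$, so $(x,t')\in\cD$. Since $\p_t\tilde w\le-1$, we have $\tilde w(x,\theta,t')\le r^2$, that is, $\tilde F(X)+t'\ge0$. Thus
\begin{equation}\label{oneside}
F-\tilde F\lesssim|X|^2L(|X|)\,\omega(|X|)\qquad\text{where }-F\le|x|^2/L(|x|)^2 .
\end{equation}

\medskip
\emph{Step 4: the caps.} We compare the level sets of $\tilde F$ with time translates of those of $F$, a familiar device for mean convex flows (see, e.g., \cite{Sz}). Let $\Omega_R$ be the set of points near the origin with $|x|\le R$ and $-t_R<F\le0$. By (A1) it lies in the ball $|X|\le2R$. Choose $\epsilon=C\omega(R)<1/3$ so that $|\cE(F)|,|\cE(\tilde F)|\le\epsilon$ on that ball. For $\epsilon'>0$ put
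$$g(F):=(1+3\epsilon)F-\frac{\epsilon'}{F+t_R}.$$
The function $\tilde F-g(F)$ tends to $+\infty$ as $F\downarrow-t_R$, so it attains its minimum on $\Omega_R$.

Suppose this happens at a point with $F<0$ and $|x|<R$. That point is not the origin, so both functions are smooth there and $\nabla\tilde F=g'(F)\nabla F\ne0$. Taking the trace of the Hessian of $\tilde F-g(F)$ over the common tangent space gives
$$1+\epsilon\ge1+\cE(\tilde F)\ge g'(F)\big(1+\cE(F)\big)\ge(1+3\epsilon)(1-\epsilon)>1+\epsilon ,$$
which is impossible. So the minimum is attained where $F=0$ or $|x|=R$. At such points \eqref{oneside} applies and $g(F)\le F$. Letting $\epsilon'\to0$, we obtain
$$F-\tilde F\lesssim\epsilon\,t_R+R^2L(R)\,\omega(R)\lesssim R^2L(R)\,\omega(R)\qquad\text{on }\Omega_R .$$

Now let $X\neq 0$ and $F(X)\le0$. Since $-F\lesssim|X|^2$, the point $X$ lies in $\Omega_R$ for $R=C|X|L(|X|)$ with $C$ large. For this $R$ we have $L(R)\simeq L(|X|)$ and $\omega(R)\lesssim L(|X|)^2\omega(|X|)$. Together with \eqref{oneside}, which covers the set $F>0$, this gives
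$$F-\tilde F\lesssim|X|^2L(|X|)^5\omega(|X|)$$
in a neighbourhood of the origin. In particular $-\tilde F\lesssim|X|^2$. We may therefore exchange $F$ and $\tilde F$, and \eqref{spreadest} follows. \hfill$\square$

\end{document}
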